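\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\eps}{\varepsilon}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ind}{{\bf 1}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Sineb}{\textup{Sine}_\beta}
\newcommand{\Airyb}{\textup{Airy}_\beta}
\newcommand{\Bess}{\textup{Bess}_{a,\beta}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\HH}{\mathcal{H}}

\begin{document}

\title{Counting points in $\beta$-ensembles: a Lee--Yang theorem and Gaussian fluctuations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that for every $\beta>0$ and every potential, the number of points of a $\beta$-ensemble in an interval is a sum of independent Bernoulli variables. The same holds for the hard edge, bulk and soft edge limits, and for every one-dimensional gas with convex repulsion. This comes from a Lee--Yang theorem for ferromagnetic integer-valued height functions on any graph and in any external field. For $\beta$-ensembles we deduce a logarithmic variance bound with no assumption on the potential, and a central limit theorem for the counting function, with optimal rate, that requires regularity only near the point considered.
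\end{abstract}

\section{Introduction}

For unitarily invariant random matrices one formula governs the number $N(I)$ of eigenvalues in an interval $I$. The eigenvalues form a determinantal process with a Hermitian kernel $K$, and so
\begin{equation}
\label{eq:product}
\E z^{N(I)}=\prod_k(1-p_k+p_kz),
\end{equation}
where the $p_k\in[0,1]$ are the eigenvalues of $K$ on $I$. That is, $N(I)$ is a sum of independent Bernoulli variables \cite{HKPV}. The central limit theorem of Costin, Lebowitz and Soshnikov \cite{CL,So}, its local version \cite{FL}, and Bernstein tail bounds all follow, whatever the potential.

The unitary ensembles are the case $\beta=2$ of a larger family. Given $\beta>0$ and a $\sigma$-finite Borel measure $\mu$ on $\rr$, the $\beta$-ensemble with $n$ points is the law
\begin{equation}
\label{eq:beta}
\frac1Z\prod_{i<j}(x_j-x_i)^\beta\prod_{i=1}^n\mu(dx_i),\qquad x_1<\dots<x_n,
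\end{equation}
provided $0<Z<\infty$. The measure $\mu$ may depend on $n$. Ensembles on the circle are included through a M\"obius map. The Gaussian weight leads to the $\Sineb$ process in the bulk \cite{VV} and to the $\Airyb$ process at the soft edge \cite{RRV}. The Laguerre weight $x^{\frac\beta2(a+1)-1}e^{-\beta x/2}$ on $(0,\infty)$, with $a>-1$, leads to the hard edge process of Ram\'irez and Rider \cite{RR}. Following Holcomb \cite{Ho} we write $\Bess$ for the square root of that process and $M_{a,\beta}(\lambda)$ for its number of points in $[0,\lambda]$.

For general $\beta$ there is no kernel, and counting functions have been studied one model at a time. Recursions and diffusions gave central limit theorems for the circular and Jacobi ensembles \cite{Ki}, for $\Sineb$ \cite{KVV}, and for $\Bess$ \cite{Ho}. The last paper also gives a large deviation principle. For classical ensembles and their bulk limit there are logarithmic variance bounds \cite{NV}, a Berry--Esseen theorem \cite{FTW}, and recently Fisher--Hartwig asymptotics \cite{CMNN} and a local law \cite{BSZ}. Beyond the classical weights, rigidity was proved by Bourgade, Erd\H{o}s and Yau \cite{BEY}. The optimal local law and the central limit theorem are due to Bourgade, Mody and Pain \cite{BMP}. Both of these works assume an analytic potential with a regular one-cut equilibrium measure.

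Here we show that (\ref{eq:product}) holds for every $\beta$ and every $\mu$. We know of no earlier result of this kind outside the classical values of $\beta$. At $\beta=1$ it can be deduced from a theorem of Purbhoo \cite{Pu}, and for $\beta=4$ see \cite{FL}. The standard general source of (\ref{eq:product}) is the strong Rayleigh property \cite{BBL}. That property forces negative correlations, whereas the truncated pair correlation of $\Sineb$ changes sign when $\beta>2$ \cite{As}. We use a different mechanism, which is that the counting function of a $\beta$-ensemble is a ferromagnetic height function.

\subsection{Results}

The first result needs only convexity of the interaction. Let $g:(0,\infty)\to\rr$ be convex and nonincreasing. By a \emph{convex gas} we mean a probability measure
\begin{equation}
\label{eq:gas}
\frac1Z\exp\Big(-\sum_{i<j}g(x_j-x_i)\Big)\prod_{i=1}^n\mu(dx_i),\qquad x_1<\dots<x_n .
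\end{equation}
The choice $g(r)=-\beta\log r$ gives (\ref{eq:beta}), and $g(r)=\beta r^{-s}$ with $s>0$ gives the Riesz gases. We write $N(x)$ for the number of points in $(-\infty,x]$. For $f:\rr\to\rr$ define the cyclic variation
\[
\|f\|=\sup_{m}\ \sup_{y_1<\dots<y_m}\Big(|f(y_1)-f(y_m)|+\sum_{j=1}^{m-1}|f(y_{j+1})-f(y_j)|\Big).
\]
The indicator of an interval has $\|f\|\le2$. We let $\kappa_k$ denote the $k$th cumulant, and $\phi,\Phi$ the standard normal density and distribution function.

\begin{theorem}
\label{thm:gas}
In any convex gas, and for any interval $I$, the count $N(I)$ is distributed as a sum of independent Bernoulli variables. More generally, let $\|f\|<\infty$, $F=\sum_if(x_i)$ and $\sigma^2=\Var F$. Then
\begin{equation}
\label{eq:LY}
\E e^{\zeta F}\ne0\qquad\text{whenever}\quad|\im\zeta|\,\|f\|<2\pi,
\end{equation}
and
\begin{equation}
\label{eq:cum}
|\kappa_k(F)|\le k!\,(\|f\|/\pi)^{k-2}\,\sigma^2,\qquad k\ge3.
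\end{equation}
If $\sigma>0$ then, with an absolute constant $C$,
\begin{equation}
\label{eq:BE}
\sup_t\big|P(F-\E F\le t\sigma)-\Phi(t)\big|\le C\|f\|/\sigma .
\end{equation}
\end{theorem}

Since $\mu$ is arbitrary, (\ref{eq:LY}) says that a partition function with complex potential cannot vanish while the imaginary part of the potential has cyclic variation below $2\pi$. By (\ref{eq:BE}), a diverging variance is enough for Gaussian fluctuations, as it is at $\beta=2$.

One particle on two sites shows that $2\pi$ is optimal. Also, the interval cannot be replaced by a general set. For two particles on the fourth roots of unity, the count in $\{1,-1\}$ has generating function proportional to $2^{\beta/2}(1+z^2)+4z$. This has non-real zeros for every $\beta>2$.

We next bound the variance for every $\beta$-ensemble.

\begin{theorem}
\label{thm:var}
There is an absolute constant $C$ such that for every $\beta$-ensemble, all $x<y$ and all $0<\eta\le y-x$,
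\[
\Var N(x,y]\le C\Big(1+\frac1\beta\Big)\log\frac{2(y-x)}\eta+C\,\E N(x,x+\eta]+C\,\E N(y,y+\eta].
\]
\end{theorem}

This extends the bound of Najnudel and Vir\'ag \cite{NV} for the circular and Gaussian ensembles to all measures, including rough, singular and discrete ones. It also gives rigidity. Suppose $\mu$ lives on $[0,1]$ and each interval of length $n^{-A}$ holds at most one point on average. Then Bernstein's inequality and a union bound give $\sup_x|N(x)-\E N(x)|\le C_{\beta,A}\log n$ with probability at least $1-1/n$.

A little regularity near one point determines the variance there.

\begin{theorem}
\label{thm:clt}
Fix $\beta>0$ and $x_0\in\rr$, and consider $\beta$-ensembles with $n$ points and measures $\mu_n$. Assume that
\begin{enumerate}[(a)]
\item some fixed compact interval contains all the points with probability $1-O(n^{-2})$;
\item on a fixed open interval $U\ni x_0$ we have $\mu_n(dx)=e^{-nV_n(x)}dx$, where $V_n\in C^2(U)$ and $V_n',V_n''$ are bounded uniformly in $n$;
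\item $\liminf_{r\to0}\liminf_{n\to\infty}\frac1{nr}\E N(x_0-r,x_0+r]>0$.
\end{enumerate}
Then
\[
\sigma_n^2:=\Var N(x_0)\sim\frac{\log n}{\beta\pi^2}.
\]
Moreover, with $m_n=\E N(x_0)$, both
\[
\sup_t\big|P(N(x_0)-m_n\le t\sigma_n)-\Phi(t)\big|\quad\text{and}\quad\sup_{k\in\zz}\Big|\sigma_nP(N(x_0)=k)-\phi\Big(\frac{k-m_n}{\sigma_n}\Big)\Big|
\]
are $O(1/\sqrt{\log n})$.
\end{theorem}

For a fixed continuous confining potential, (c) says that the equilibrium measure has positive lower density at $x_0$. Elsewhere there may be any number of cuts, hard edges and critical points. The Berry--Esseen rate cannot be improved, because $N(x_0)$ is an integer.

The Bernoulli structure passes to local limits. At the hard edge the two limit theorems of \cite{Ho} then become statements about the $p_k$. Those theorems say that $(M_{a,\beta}(\lambda)-2\lambda/\pi)/\sqrt{\log\lambda}\Rightarrow\mathcal N(0,\frac1{\beta\pi^2})$, and that $M_{a,\beta}(\lambda)/\lambda$ satisfies a large deviation principle with speed $\lambda^2$ and an explicit good rate function $\beta I_{\Bess}$.

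\begin{theorem}
\label{thm:edge}
Fix $\beta>0$. For any point process that is a limit in law of $\beta$-ensembles in the vague topology, the number of points in a bounded interval is a sum of independent Bernoulli variables. This applies to $\Sineb$, to $\Airyb$, and to the hard edge. In particular
\[
\E z^{M_{a,\beta}(\lambda)}=\prod_{k\ge1}\big(1-p_k(\lambda)+p_k(\lambda)z\big),\qquad p_k(\lambda)\in[0,1].
\]
As $\lambda\to\infty$ we have $\sum_kp_k(1-p_k)\sim\frac{\log\lambda}{\beta\pi^2}$, and
\begin{equation}
\label{eq:profile}
\frac1\lambda\#\Big\{k:\frac{p_k}{1-p_k}\ge e^{-t\lambda}\Big\}\to\Gamma'(t)
\end{equation}
at each $t\in\rr$ where $\Gamma(t)=\sup_\rho(t\rho-\beta I_{\Bess}(\rho))$ is differentiable.
\end{theorem}

The $p_k(\lambda)$ are the general $\beta$ analogue of the eigenvalues of the Bessel kernel.

All of this rests on a theorem about height functions. Call $w:\zz\to[0,\infty)$ \emph{admissible} if it has one of two forms:
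\begin{itemize}
\item $w(k)=e^{-Jk^2+sk}$ with $J\ge0$ and $s\in\rr$;
\item $w$ is supported on one integer or on two consecutive integers.
\end{itemize}
For a finite set $V$ let $\HH$ be the set of functions $H:V\to\zz$ modulo constants.

\begin{theorem}
\label{thm:height}
Take a finite directed multigraph on $V$ with an admissible weight $w_e$ on each edge. Suppose that
\[
P(H)\propto\prod_{e=(u,v)}w_e(H_v-H_u)
\]
defines a probability measure on $\HH$. Let $\theta\in\rr^V$ with $\sum_v\theta_v=0$, and let $F=\sum_v\theta_vH_v$. Then (\ref{eq:LY}), (\ref{eq:cum}) and (\ref{eq:BE}) hold with $\|\theta\|_1=\sum_v|\theta_v|$ in place of $\|f\|$.
\end{theorem}

This covers the discrete Gaussian model on any graph, at any temperature and in any field. After halving the heights and rounding down, it also covers the six-vertex model with weights $c\ge\max(a,b)$. In these models a height difference is therefore asymptotically Gaussian whenever its variance diverges. See \cite{FS,DKMO} for results on divergence, and \cite{BPR} for Gaussian limits at high temperature by renormalization. The closest structural result that we know is Sheffield's theorem that height differences are log-concave for convex gradient interactions \cite{Sh}. Convexity alone cannot give (\ref{eq:LY}), as one edge with weight $\ind_{\{0,1,2\}}$ shows.

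The proof minimizes $|\E e^{iF}|$ over all ferromagnetic interactions and all fields at once. After a small perturbation of the problem, the minimizer turns out to be a random walk with independent steps along some ordering of the vertices. For such a walk the theorem is immediate. Reducing an inequality to one-dimensional extremal measures is the localization method of Lov\'asz and Simonovits \cite{LS}. The use of Gaussian tilts that preserve one observable comes from the stochastic localization argument of Eldan, Koehler and Zeitouni \cite{EKZ}. What we add is a family of tilts that preserves ferromagnetism and is large enough to force the random walk structure.

Section 2 proves Theorem \ref{thm:height}, and Section 3 deduces Theorem \ref{thm:gas}. Sections 4, 5 and 6 prove Theorems \ref{thm:var}, \ref{thm:clt} and \ref{thm:edge} in turn.

\section{The zeros for a height function}

We first recall how a zero-free strip controls cumulants. The reflection argument is due to Michelen and Sahasrabudhe \cite{MS}.

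\begin{proposition}
\label{prop:cum}
Let $X$ take finitely many real values, and suppose that $\E e^{\zeta X}\ne0$ for $|\im\zeta|<2b$. Then $|\kappa_k(X)|\le k!\,b^{2-k}\Var X$ for $k\ge3$.
\end{proposition}

\begin{proof}
Let $u(s,y)=\log|\E e^{(s+iy)X}|$ and $0<c<b$. The function $u(s,y)-u(s,2c-y)$ is harmonic on $0\le y\le c$. It vanishes for $y=c$ and is nonnegative for $y=0$. It tends to $0$ uniformly as $s\to\pm\infty$, since an extreme value of $X$ then dominates. So it is nonnegative on the strip, which gives $\partial_yu(s,c)\le0$.

Hence $\psi(\zeta)=\frac d{d\zeta}\log\E e^{\zeta X}=\sum_{k\ge0}\kappa_{k+1}\zeta^k/k!$ has $\im\psi\ge0$ for $0<\im\zeta<b$. For $r<b$ and $k\geq 1$,
\[
\frac{\kappa_{k+1}r^k}{k!}=\frac2\pi\int_0^\pi\im\psi(re^{i\alpha})\sin(k\alpha)\,d\alpha .
\]
Since $|\sin k\alpha|\le k\sin\alpha$, the left side is at most $k\kappa_2r$ in absolute value. Let $r\uparrow b$.
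\end{proof}

Fix $o\in V$ and represent elements of $\HH$ with $H_o=0$. A \emph{ferromagnet} is a probability measure on $\HH$ proportional to $e^{-Q(H)+\ell(H)}$, where $\ell$ is real and linear and
\[
Q(H)=\sum_{\{u,v\}\subset V}J_{uv}(H_u-H_v)^2,\qquad J_{uv}\ge0 .
\]
Fix a finite set $\Omega\subset\HH$. Let $\KK$ be the set of probability measures supported in $\Omega$ that are total variation limits of ferromagnets. It is a closed subset of a simplex, so it is compact.

For each $\nu\in\KK$ choose ferromagnets $\nu^k\to\nu$ whose couplings converge, $J^k_{uv}\to J_{uv}\in[0,\infty]$. A \emph{direction} for $\nu$ is a function on $\HH$ of one of the forms
\begin{align}
\gamma(H)&=H_u-H_v,\label{eq:dir1}\\
\gamma(H)&=H_w-(1-\tau)H_u-\tau H_v,\qquad\text{where }0<\tau<1\text{ and }J_{uv}>0.\label{eq:dir2}
\end{align}
Here $u,v,w$ are distinct vertices. We need two lemmas, which are proved after the theorem.

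\begin{lemma}
\label{lem:tilt}
Let $\gamma$ be a direction for $\nu\in\KK$ and let $\bar\gamma=\gamma-\E_\nu\gamma$. For all small real $\eta$, the probability measure $\nu_\eta\propto e^{\eta\bar\gamma-\eta^2\bar\gamma^2/2}\,\nu$ belongs to $\KK$.
\end{lemma}

\begin{lemma}
\label{lem:walk}
Let $\nu\in\KK$ and $Y:\Omega\to\rr$. Suppose that every direction $\gamma$ with $\Cov_\nu(\gamma,Y)=0$ is $\nu$-a.s.\ constant. Then under $\nu$
\[
H=H^*+\sum_{j=1}^r\xi_j\ind_{U_j}\qquad\text{modulo constants}.
\]
Here $r<|V|$, the function $H^*$ and the sets $U_j\subset V$ are deterministic, and the $\xi_j$ are independent. Each $\xi_j$ is supported on one integer or on two consecutive integers.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:height}]
\emph{Step 1: a lower bound on $\KK$.} Suppose $\KK$ is nonempty and $\|\theta\|_1<2\pi$. Set
\[
c_0=\cos(\|\theta\|_1/4)^{|V|}>0,\qquad\delta(t)=\min_{\nu\in\KK}|\E_\nu e^{itF}|,\quad0\le t\le1.
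\]
We will show that $\delta(t)>0$ implies $\delta(t)\ge c_0$. As $\Omega$ is finite, $\delta$ is continuous, and $\delta(0)=1$. It will follow that $\delta(1)\ge c_0$.

Fix $t$ with $\delta(t)>0$ and let $\eps>0$. Let $\nu$ minimize
\[
\Psi(\nu)=|\E_\nu e^{itF}|-\eps\sum_{H\in\Omega}\nu(H)^2
\]
over $\KK$. Then $0<|\E_\nu e^{itF}|\le\delta(t)+\eps$. Choose $\alpha\in\rr$ so that $A=\E_\nu e^{i(tF-\alpha)}$ is positive, and put $Y=\sin(tF-\alpha)$.

Let $\gamma$ be a direction with $\Cov_\nu(\gamma,Y)=0$. Since $e^{x-x^2/2}=1+x+O(x^3)$, the measures of Lemma \ref{lem:tilt} satisfy $\nu_\eta=(1+\eta\bar\gamma)\nu+O(\eta^3)$. Therefore
\[
\E_{\nu_\eta}e^{i(tF-\alpha)}=A+\eta B+O(\eta^3),
\]
where $B$ is real by the choice of $\gamma$. As $A>0$, the modulus is also $A+\eta B+O(\eta^3)$. This gives
\[
\Psi(\nu_\eta)+\Psi(\nu_{-\eta})-2\Psi(\nu)=-2\eps\eta^2\sum_{H\in\Omega}\bar\gamma(H)^2\nu(H)^2+O(\eta^3).
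\]
The left side is nonnegative, so $\gamma$ is $\nu$-a.s.\ constant.

Lemma \ref{lem:walk} now applies. Under $\nu$ we have $tF=\text{const}+\sum_j\Theta_j\xi_j$ with $\Theta_j=t\sum_{v\in U_j}\theta_v$. Because $\theta$ sums to zero, $|\Theta_j|\le\|\theta\|_1/2<\pi$. For $p\in[0,1]$ we have $|1-p+pe^{i\Theta_j}|\ge\cos(\Theta_j/2)$, so independence gives $|\E_\nu e^{itF}|\ge c_0$. Thus $\delta(t)\ge c_0-\eps$, and $\eps$ was arbitrary.

\emph{Step 2: finite support.} Suppose the edges with finitely supported weights connect $V$, so that $P$ has a finite support $\Omega$. A weight with support $\{p,p+1\}$ is the decreasing limit of $ce^{sk-J(k-p)(k-p-1)}$ as $J\to\infty$, for suitable $c$ and $s$. A weight with support $\{p\}$ is the decreasing limit of $ce^{-J(k-p)^2}$. By dominated convergence $P\in\KK$. The same holds for the tilt of $P$ by $e^{(\re\zeta)F}$, which only changes the linear term. Applying Step 1 to this tilt and to $(\im\zeta)\theta$ proves (\ref{eq:LY}). Proposition \ref{prop:cum} then gives (\ref{eq:cum}).

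\emph{Step 3: the general case.} The edges whose weights have finite support or $J>0$ must connect $V$. Otherwise, shifting one component by $k$ would multiply the weight by $e^{sk}$, which is not summable over $\zz$. Hence $F$ has all exponential moments.

Join each $v\ne o$ to $o$ by a new path of $2k$ edges, half with weight $\ind_{\{0,1\}}$ and half with weight $\ind_{\{-1,0\}}$. Put $\theta=0$ on the new vertices. Step 2 applies to this larger graph. Summing out the new vertices multiplies $P(H)$ by a constant times $\prod_v\binom{2k}{k+H_v}/\binom{2k}k$. This product is at most $1$ and tends to $1$ as $k\to\infty$. So the moment generating functions of $F$ converge locally uniformly. Hurwitz's theorem gives (\ref{eq:LY}), and (\ref{eq:cum}) passes to the limit.

Finally, (\ref{eq:cum}) implies (\ref{eq:BE}). Let $X=(F-\E F)/\sigma$ and $\Delta=\pi\sigma/\|\theta\|_1$. For $|t|\le\Delta/8$ the cumulant series gives
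\[
|\log\E e^{itX}+t^2/2|\le2|t|^3/\Delta\le t^2/4 .
\]
Hence $|\E e^{itX}-e^{-t^2/2}|\le2\Delta^{-1}|t|^3e^{-t^2/4}$ on this range. Esseen's smoothing inequality gives the bound $C/\Delta$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:tilt}]
The factor $e^{\eta\bar\gamma-\eta^2\bar\gamma^2/2}$ is positive and bounded on $\HH$. So the tilts of $\nu^k$ by this factor converge to $\nu_\eta$ in total variation. The tilt changes $\ell$ and adds $\eta^2\gamma^2/2$ to $Q$. For (\ref{eq:dir1}) this increases one coupling. For (\ref{eq:dir2}) we use
\[
\gamma^2=(1-\tau)(H_w-H_u)^2+\tau(H_w-H_v)^2-\tau(1-\tau)(H_u-H_v)^2 .
\]
The only coupling that decreases is $J^k_{uv}$. It remains nonnegative for large $k$ if $\eta^2<J_{uv}$. In both cases the tilted measures are ferromagnets for large $k$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:walk}]
Put $\Lambda_v=\Cov_\nu(H_v,Y)$. Let $V_0,\dots,V_r$ be the level sets of $\Lambda$, in increasing order of value. By the hypothesis for (\ref{eq:dir1}), $H_u-H_v$ is a.s.\ constant when $u$ and $v$ lie in the same level set.

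We claim that $J_{uv}=0$ if $u\in V_i$, $v\in V_j$ and $j\ge i+2$. Suppose not. Take $w\in V_{i+1}$ and $\tau\in(0,1)$ with $\Lambda_w=(1-\tau)\Lambda_u+\tau\Lambda_v$. The direction $\gamma$ in (\ref{eq:dir2}) is uncorrelated with $Y$, so it is a.s.\ constant. On the other hand $H_v-H_u$ is not constant, since $\Lambda_u\ne\Lambda_v$. Choose $H,H'$ in the support of $\nu$ such that $D=H'-H$ has $D_u<D_v$. From $\gamma(D)=0$ we get $D_u<D_w<D_v$.

Let $D^+=\max(D-D_w,0)$. Both $D^+$ and $D-D^+$ are nondecreasing functions of $D$, so their increments between two vertices never have opposite signs. For any ferromagnet, writing $Q(\cdot,\cdot)$ for the bilinear form, this gives
\[
Q(H)+Q(H')-Q(H+D^+)-Q(H'-D^+)=2Q(D^+,D-D^+)\ge0 .
\]
The linear terms cancel, and in the limit
\[
\nu(H+D^+)\,\nu(H'-D^+)\ge\nu(H)\,\nu(H')>0 .
\]
So $H+D^+$ is in the support, which forces $\gamma(D^+)=0$. But $\gamma(D^+)=-\tau(D_v-D_w)\ne0$. This proves the claim.

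Fix $H^*$ in the support and let $U_j=V_j\cup\dots\cup V_r$. Every point of the support has the form $H^\xi=H^*+\sum_{j=1}^r\xi_j\ind_{U_j}$ for a unique $\xi\in\zz^r$. By the claim, for each fixed $\xi\in\zz^r$,
\[
\frac{\nu^k(H^\xi)}{\nu^k(H^*)}=(1+o(1))\prod_{j=1}^rq^k_j(\xi_j),\qquad q^k_j(m)=e^{-a^k_jm^2+b^k_jm}.
\]
Here $a^k_j\ge0$ is the total coupling between $V_{j-1}$ and $V_j$. Taking $\xi$ with one nonzero coordinate shows that $q^k_j$ converges pointwise to a finitely supported function $q_j$. So $\nu(H^\xi)\propto\prod_jq_j(\xi_j)$, and the $\xi_j$ are independent.

Each $q^k_j$ is log-concave, so the support of $q_j$ is an interval of integers. If it contained three points then $a^k_j$ and $b^k_j$ would converge, and $q_j$ would be positive everywhere. So it has at most two points.
\end{proof}

\section{From heights to particles}
\label{sec:particles}

We start by reducing to finitely many sites. Given a convex gas and countably many bounded measurable observables, there are gases with the same $n$ and $g$, and with finitely supported $\mu$, along which the expectations of these observables converge. To see this, first restrict $\mu$ to an increasing sequence of bounded sets of finite measure. The resulting gases converge in total variation. On such a set the density in (\ref{eq:gas}) is bounded. We may then replace $\mu$ by the empirical measure of independent samples from $\mu/\mu(\rr)$ and use the strong law for $U$-statistics.

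Now let $\mu$ have atoms $y_1<\dots<y_m$ with masses $c_1,\dots,c_m$. Encode a configuration by $H_0=0$ and $H_j=N(y_j)$. We regard $H$ as a height function on $V=\{0,\dots,m-1\}$, with the convention $H_m=H_0+n$.

Take $L>y_m-y_1$. Let $\varrho$ be the measure $g''$ on $(0,L)$ together with an atom of mass $-g'(L-)$ at $L$. It is nonnegative, and $g(r)=g(L)+\int(s-r)_+\,\varrho(ds)$ for $0<r\le L$. Also, $(s-|x-x'|)_+$ is the Lebesgue measure of the set of $u$ for which $x,x'\in(u,u+s]$. Summing over pairs of particles gives
\begin{equation}
\label{eq:energy}
\sum_{i<j}g(x_j-x_i)=\binom n2g(L)+\iint\binom{N(u,u+s]}2\,du\,\varrho(ds).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:gas}]
First let $\mu$ be finitely supported. Only intervals containing at least two sites contribute to (\ref{eq:energy}), and these have finite total measure. Grouping them by the sites they contain, we find
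\[
P(H)\propto\prod_{j=1}^mc_j^{H_j-H_{j-1}}\ind_{\{0,1\}}(H_j-H_{j-1})\prod_{0\le i<j\le m}\exp\Big(-A_{ij}\binom{H_j-H_i}2\Big)
\]
with $0\le A_{ij}<\infty$. Up to constants each factor is an admissible weight, including those that involve $H_m=H_0+n$. Summation by parts gives
\[
F=nf(y_m)+\big(f(y_m)-f(y_1)\big)H_0+\sum_{j=1}^{m-1}\big(f(y_j)-f(y_{j+1})\big)H_j .
\]
The coefficients of the $H_j$ sum to zero, and their absolute values sum to at most $\|f\|$. So Theorem \ref{thm:height} gives (\ref{eq:LY}) and (\ref{eq:cum}).

For general $\mu$ choose finitely supported approximations along which all moments of $F$ converge. Since $|F|\le n\sup|f|$, the moment generating functions converge locally uniformly. Then (\ref{eq:LY}) follows from Hurwitz's theorem and (\ref{eq:cum}) passes to the limit. As before, (\ref{eq:cum}) implies (\ref{eq:BE}).

For $f=\ind_I$, (\ref{eq:LY}) says that the polynomial $\E z^{N(I)}$ has no zeros outside $(-\infty,0]$. It equals $1$ at $z=1$, so it has the form (\ref{eq:product}).
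\end{proof}

\section{The variance of the counting function}

From here on $g(r)=-\beta\log r$. We will use the following discrete Pr\'ekopa--Leindler inequality. The rounding is done in each coordinate.

\begin{proposition}[Klartag, Lehec \cite{KL}; see also \cite{HKS}]
\label{prop:PL}
Let $f_1,\dots,f_4:\zz^d\to[0,\infty)$ satisfy
\[
f_1(x)f_2(y)\le f_3\big(\lfloor\tfrac{x+y}2\rfloor\big)f_4\big(\lceil\tfrac{x+y}2\rceil\big)\qquad\text{for all }x,y\in\zz^d .
\]
Then $(\sum f_1)(\sum f_2)\le(\sum f_3)(\sum f_4)$.
\end{proposition}

We derive concentration from it by the method of Maurey \cite{Ma}. The rounding produces a term that is linear in $t$ in (\ref{eq:mgf}) below. By itself this would only bound the variance of a count by the square of a logarithm. Theorem \ref{thm:gas} removes that loss.

\begin{proposition}
\label{prop:flow}
For $j\in L^1(\rr^2)$ consider the linear statistic
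\[
F=\sum_if(x_i)=\iint j(x,y)\big(N(y)-N(x)\big)dx\,dy,
\]
and put $\mathcal D=\iint j(x,y)^2(x-y)^2dx\,dy$. In every $\beta$-ensemble,
\begin{align}
\log\E e^{t(F-\E F)}\le\log\big(\E e^{tF}\,\E e^{-tF}\big)&\le|t|\,\|j\|_1+\frac{2t^2}\beta\mathcal D,\qquad t\in\rr,\label{eq:mgf}\\
\Var F&\le2\|f\|\,\|j\|_1+\frac4\beta\mathcal D .\label{eq:varflow}
\end{align}
\end{proposition}

\begin{proof}
The first inequality is Jensen's. For the second we may assume that $\mu$ is finitely supported, and we use the notation of Section \ref{sec:particles}. Let $H,H'$ encode two configurations. Then $H^\flat=\lfloor(H+H')/2\rfloor$ and $H^\sharp=\lceil(H+H')/2\rceil$ also encode configurations of $n$ points, and $H^\flat+H^\sharp=H+H'$.

For an interval with endpoints $x,y$ let $k,k',k^\flat,k^\sharp$ be the four counts, and put $d=d(x,y)=|k-k'|$. We have $|k^\flat-k^\sharp|\le1$, and $k^\flat-k^\sharp$ has the same parity as $d$. Hence
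\[
\binom k2+\binom{k'}2-\binom{k^\flat}2-\binom{k^\sharp}2=\frac{d^2-(k^\flat-k^\sharp)^2}4\ge\frac{(d-1)_+^2}4 .
\]
Use (\ref{eq:energy}), where $\varrho(ds)=\beta s^{-2}ds$ on $(0,L)$, and let $L\to\infty$. The site weights cancel, and we get
\[
P(H)P(H')\le P(H^\flat)P(H^\sharp)\exp\Big(-\frac\beta8\iint_{\rr^2}\frac{(d-1)_+^2}{(x-y)^2}\,dx\,dy\Big).
\]
Next, $t(F(H)-F(H'))\le\iint|tj|\,d$, and pointwise
\[
|tj|\,d-\frac{\beta(d-1)_+^2}{8(x-y)^2}\le|tj|+\frac{2t^2}\beta j^2(x-y)^2 .
\]
Let $B$ be the right side of (\ref{eq:mgf}). We have shown that Proposition \ref{prop:PL} applies to the functions $Pe^{tF}$, $Pe^{-tF}$, $e^BP$ and $P$ on $\zz^{m-1}$. This proves (\ref{eq:mgf}).

If $f$ is not constant, take $t=1/\|f\|$. By (\ref{eq:cum}),
\[
\log\big(\E e^{tF}\,\E e^{-tF}\big)=2\sum_{k\ge1}\frac{\kappa_{2k}t^{2k}}{(2k)!}\ge t^2\Var F\,\Big(1-\frac2{\pi^2-1}\Big)\ge\frac{t^2}2\Var F .
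\]
Together with (\ref{eq:mgf}) this gives (\ref{eq:varflow}).
\end{proof}

We need two special cases. Write $\omega_\eta(x)=\frac\eta{\pi(x^2+\eta^2)}$, and write $\bar N_I=\frac1{|I|}\int_IN(x)dx$ for the average of the counting function over an interval $I$.

\begin{lemma}
\label{lem:two}
The following hold in every $\beta$-ensemble.
\begin{enumerate}[(i)]
\item Let $f$ be absolutely continuous with $f(\pm\infty)=0$, and suppose $|f'|\le A\omega_\eta$ for some $\eta>0$. Then $F=\sum f(x_i)$ satisfies $\log\E e^{t(F-\E F)}\le A|t|+A^2t^2/\beta$.
\item Let $I_0,\dots,I_K$ be adjacent intervals, listed from left to right. Suppose neighboring lengths differ by a factor of at most $2$. Then $\Var(\bar N_{I_K}-\bar N_{I_0})\le(4+18/\beta)K$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i) we have $F=-\int f'N$ and $\int f'=0$, so we may take $j(x,y)=f'(x)\omega_\eta(y)$. Then $\|j\|_1\le A$ and $\mathcal D\le A^2/(2\pi^2)$. For (ii) take $j=\sum_k\ind_{I_{k-1}\times I_k}/(|I_{k-1}||I_k|)$. Then $\|j\|_1=K$ and $\mathcal D\le9K/2$. The function $f$ is a trapezoid of height $1$, so $\|f\|=2$.
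\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:var}]
Write $\bar N_r(x)=\bar N_{[x+r,x+2r]}$. The variance of a sum of independent Bernoulli variables is at most its mean. Since $\bar N_r(x)-N(x)$ is an average of counts $N(x,u]$ with $u\le x+2r$, Theorem \ref{thm:gas} gives
\begin{equation}
\label{eq:micro}
\Var\big(\bar N_r(x)-N(x)\big)\le\E N(x,x+2r].
\end{equation}
Let $L=y-x$ and $r=2^{-K}L$, where $K\ge1$ is minimal with $2r\le\eta$. Then $K\le C\log(2L/\eta)$. We decompose $N(x,y]$ as
\[
\big(N(y)-\bar N_r(y)\big)+\big(\bar N_r(y)-\bar N_L(y)\big)+\big(\bar N_L(y)-\bar N_r(x)\big)+\big(\bar N_r(x)-N(x)\big).
\]
The outer terms are controlled by (\ref{eq:micro}). Lemma \ref{lem:two}(ii) applies to the second term with the intervals $[y+2^kr,y+2^{k+1}r]$, $0\le k\le K$. It applies to the third with the intervals $[x+2^kr,x+2^{k+1}r]$, $0\le k\le K$, followed by $[y+L,y+2L]$.
\end{proof}

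\section{The central limit theorem}

If $X$ is a sum of independent Bernoulli variables with variance $\sigma^2>0$, then
\begin{equation}
\label{eq:LLT}
\sup_{k\in\zz}\big|\sigma P(X=k)-\phi\big((k-\E X)/\sigma\big)\big|\le C/\sigma
\end{equation}
with an absolute constant $C$; see \cite{Pi}. By this and Theorem \ref{thm:gas}, only the variance in Theorem \ref{thm:clt} remains to be found. We compute it from loop equations, in the manner of Johansson \cite{Jo}. The previous section supplies the a priori estimates, which is why no global regularity is needed.

\begin{proof}[Proof of Theorem \ref{thm:clt}]
Take $x_0=0$, and shrink $U$ so that it is bounded. Constants may now depend on $\beta$ and on the data in (a)--(c). Choose $R\ge1$ so that $[-R,R]$ contains $U$ and the interval in (a). The ensemble with $\mu_n$ restricted to $[-R,R]$ can be coupled to agree with the original one with probability $1-O(n^{-2})$. This changes counts by $O(1)$ in $L^2$, so we may assume that $\mu_n$ is supported in $[-R,R]$. For complex variables $\Var X=\E|X-\E X|^2$, and $\Cov$ is bilinear.

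\emph{Step 1: a priori bounds.} For $z=i\eta$ with $\eta>0$ put
\[
S(z)=\sum_i\frac1{z-x_i},\qquad h_\eta=\int N\omega_\eta=\sum_i\Big(\frac12-\frac1\pi\arctan\frac{x_i}\eta\Big).
\]
Then $\partial_\eta h_\eta=-\frac1\pi\re S(i\eta)$. Lemma \ref{lem:two}(i), applied to real and imaginary parts, gives
\begin{equation}
\label{eq:Smom}
\E|S(z)-\E S(z)|^4+\Var S'(z)\le C\eta^{-4}.
\end{equation}
It also shows that $h_\eta-\bar N_{[\eta,2\eta]}$ has bounded variance, as does $h_\eta-h_{\eta'}$ when $\eta\le\eta'\le2\eta$. Using part (ii) and $\bar N_{[R,2R]}=n$ we get
\begin{equation}
\label{eq:hvar}
\Var(h_\eta-h_{\eta'})\le C\log(2\eta'/\eta)\quad\text{for }\eta\le\eta',\qquad\Var h_R\le C.
\end{equation}
Finally, integrate the bound of Theorem \ref{thm:var} over $x\in[-R,R]$, with $y=R+1$ and $\eta=1/n$. This gives
\begin{equation}
\label{eq:intvar}
\int\Var N(x)\,dx\le C\log n .
\end{equation}

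\emph{Step 2: the loop equation.} Let $\chi\in C_c^\infty(U)$ equal $1$ near $0$. For $z=i\eta$ with $0<\eta\le1$ let $\xi(x)=\chi(x)/(z-x)$. Make the change of variables $x\mapsto x+t\re\xi(x)$ and differentiate at $t=0$, then do the same with $\im\xi$. For every smooth symmetric function $G$ of the points this gives
\begin{equation}
\label{eq:loop}
\E[G\mathcal L]=-\E\sum_i\xi(x_i)\,\partial_iG,
\end{equation}
where
\[
\mathcal L=\frac\beta2\sum_{i,j}\xi[x_i,x_j]+\Big(1-\frac\beta2\Big)\sum_i\xi'(x_i)-n\sum_iV_n'(x_i)\xi(x_i).
\]
Here $\xi[x,y]=(\xi(x)-\xi(y))/(x-y)$ and $\xi[x,x]=\xi'(x)$. Set $v=V_n'(0)$ and
\[
\psi_z(x)=\frac{1-\chi(x)}{z-x},\qquad k_z(x)=\frac{\chi(x)V_n'(x)-v}{z-x},\qquad T(z)=S(z)-\frac{nv}\beta .
\]
Completing the square, we find
\begin{gather*}
\mathcal L=\frac\beta2T(z)^2-\Big(1-\frac\beta2\Big)S'(z)-W_z,\\
W_z=\frac{n^2v^2}{2\beta}+\frac\beta2\sum_{i,j}\psi_z[x_i,x_j]+\Big(1-\frac\beta2\Big)\sum_i\psi_z'(x_i)+n\sum_ik_z(x_i).
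\end{gather*}
The quantities $\psi_z$, $k_z$ and $W_z$ also make sense at $z=0$, where they are real. The functions $\psi_z$ are bounded in $C^2$, and $\psi_z-\psi_0=O(\eta)$ in $C^1$. By (b),
\[
|k_z|\le C,\qquad|k_z'(x)|\le\frac C{|z-x|},\qquad|k_z(x)-k_0(x)|\le\frac{C\eta}{|z-x|}.
\]
In particular $|W_z|\le Cn^2$. Let $\tilde W_z$ be the constant obtained from $W_z$ by replacing $\sum_i\delta_{x_i}$ with its mean in each sum. Integration by parts gives
\[
|W_z-\tilde W_z|\le Cn\int_{-R}^R\frac{|N(x)-\E N(x)|}{|z-x|}\,dx .
\]
By Cauchy--Schwarz and (\ref{eq:intvar}),
\begin{equation}
\label{eq:Wvar}
\Var W_z\le Cn^2\eta^{-1}\log n .
\end{equation}

\emph{Step 3: the mean.} Let $s(z)=\E T(z)/n$. Then $\im s(z)<0$, and
\begin{equation}
\label{eq:ims}
\E\sum_i\frac1{|z-x_i|^2}=\frac{n|\im s(z)|}\eta,\qquad\E N[-\eta,\eta]\le2n\eta\,|\im s(z)| .
\end{equation}
Take $G=1$ in (\ref{eq:loop}) and use (\ref{eq:Smom}) and (\ref{eq:ims}). We get
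\[
s(z)^2=\frac{2\E W_z}{\beta n^2}+O\Big(\frac{|s(z)|}{n\eta}+\frac1{(n\eta)^2}\Big).
\]
So $|s(z)|\le C$ for $1/n\le\eta\le1$. On this range (\ref{eq:ims}) and Cauchy--Schwarz give $\E\sum_i\eta/|z-x_i|\le Cn\sqrt\eta$, and hence $|\E W_z-\E W_0|\le Cn^2\sqrt\eta$. Thus
\[
s(z)^2=b_n+O\big(\sqrt\eta+(n\eta)^{-1}\big),
\]
where $b_n=2\E W_0/(\beta n^2)$ is real and bounded.

By (c) and (\ref{eq:ims}) there is $c>0$ such that $|\im s(i\eta)|\ge c$ for each small fixed $\eta$ and all large $n$. The imaginary part of the last display then shows that $\re s(i\eta)$ is small. The real part shows that $b_n\le-c^2/2$ for large $n$. Write $b_n=-q^2$ with $q=q_n>0$. Since $\im s<0$ we have $|s-iq|\ge q$, and so
\begin{equation}
\label{eq:mean}
s(i\eta)=-iq+O\big(\sqrt\eta+(n\eta)^{-1}\big),\qquad1/n\le\eta\le1 .
\end{equation}

\emph{Step 4: the covariance.} Fix $0<\eps<1/2$ and let
\[
\eta_0=n^{-1+\eps},\qquad\eta_1=n^{-\eps},\qquad G=h_{\eta_0}-h_{\eta_1}.
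\]
By (\ref{eq:micro}), (\ref{eq:ims}) and Step 1, $N(0)-h_{1/n}$ has bounded variance. So (\ref{eq:hvar}) gives, with $C$ independent of $\eps$,
\begin{equation}
\label{eq:approx}
\Var G\le C\log n,\qquad\Var(N(0)-G)\le C(1+\eps\log n).
\end{equation}

Let $2\eta_0\le\eta\le\eta_1/2$. The error terms below are uniform on this range. We apply (\ref{eq:loop}) to $G-\E G$. By (\ref{eq:Smom}), (\ref{eq:Wvar}) and (\ref{eq:approx}), the left side is
\[
\beta n\,s(z)\Cov(G,S(z))+O\big(\eta^{-2}\sqrt{\log n}+n\eta^{-1/2}\log n\big),
\]
and the error is $o(n/\eta)$. The right side is
\[
\E\sum_i\frac{\omega_{\eta_0}(x_i)-\omega_{\eta_1}(x_i)}{z-x_i}+O(n).
\]
For $\tau\in\{\eta_0,\eta_1\}$ and $w=i\tau$ we have $|z-w|\ge(\eta+\tau)/3$. Partial fractions and (\ref{eq:mean}) give
\[
\E\sum_i\frac{\omega_\tau(x_i)}{z-x_i}=\frac n{2\pi i}\bigg(\frac{\overline{s(w)}-s(z)}{z-\bar w}-\frac{s(w)-s(z)}{z-w}\bigg)=\frac{n(q+o(1))}{\pi i(\eta+\tau)} .
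\]
Dividing by $\beta ns(z)=\beta n(-iq+o(1))$, we obtain
\[
\Cov(G,S(i\eta))=\frac1{\beta\pi}\Big(\frac1{\eta+\eta_0}-\frac1{\eta+\eta_1}\Big)+o(1/\eta).
\]
Now let $\tilde G=h_{2\eta_0}-h_{\eta_1/2}=\frac1\pi\int_{2\eta_0}^{\eta_1/2}\re S(i\eta)\,d\eta$. Integrating in $\eta$ gives
\[
\Cov(G,\tilde G)=\frac{1-2\eps+o(1)}{\beta\pi^2}\log n .
\]
By (\ref{eq:hvar}) the variance of $G-\tilde G$ is bounded, so $\Var G$ has the same asymptotics. Combining this with (\ref{eq:approx}) and letting $\eps\to0$ finishes the proof.
\end{proof}

\section{The hard edge and other local limits}

A limit of sums of independent Bernoulli variables can have a Poisson component. The Gaussian tails in Lemma \ref{lem:two} rule this out.

\begin{proof}[Proof of Theorem \ref{thm:edge}]
Let $\mathcal X$ be the limit process and let $I$ be an interval with closure in $(-r,r)$. Let $f$ be the trapezoid that equals $1$ on $[-r,r]$ and vanishes outside $[-2r,2r]$. The statistics $F_n=\sum f(x_i)$ of the approximating ensembles converge in law to $F=\int f\,d\mathcal X$. By Lemma \ref{lem:two}(i),
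\begin{equation}
\label{eq:tail}
\log\E e^{t(F_n-\E F_n)}\le C(|t|+t^2),
\end{equation}
where $C$ depends only on $\beta$. Together with tightness this shows that $\E F_n$ is bounded. Hence all exponential moments converge, and $F$ also satisfies (\ref{eq:tail}).

The count in $I$ is at most $F_n$. So if the endpoints of $I$ a.s.\ carry no point of $\mathcal X$, the generating functions of the counts converge locally uniformly to $\mathcal G(z)=\E z^{\mathcal X(I)}$. By Theorem \ref{thm:gas} and Hurwitz's theorem, $\mathcal G$ has no zeros outside $(-\infty,0]$. Only countably many endpoints were excluded. A second limit, with dominated convergence, extends the conclusion to every $I$.

By (\ref{eq:tail}), $\log|\mathcal G(z)|\le C'\log^2(2+|z|)$, so $\mathcal G$ is entire of order zero. Hadamard's theorem and $\mathcal G(1)=1$ give the product (\ref{eq:product}). Affine images of $\beta$-ensembles are $\beta$-ensembles, so this covers the three local limits of \cite{VV,RRV,RR}.

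Now let $\mathcal X$ be the hard edge process, so that $M=M_{a,\beta}(\lambda)=\mathcal X[0,\lambda^2]$. The central limit theorem of \cite{Ho} forces $\Var M\to\infty$. As $M$ is a sum of independent Bernoulli variables, $(M-\E M)/\sqrt{\Var M}$ is then asymptotically standard normal. By convergence of types,
\[
\sum_kp_k(1-p_k)=\Var M\sim\frac{\log\lambda}{\beta\pi^2},\qquad\E M=\frac{2\lambda}\pi+o\big(\sqrt{\log\lambda}\big).
\]

Taking $r=2\lambda^2$ above, we have $M\le F\le M_{a,\beta}(2\lambda)$. So (\ref{eq:tail}) gives $\log\E e^{t\lambda M}\le C_t\lambda^2$ for each $t$ and large $\lambda$. Varadhan's lemma therefore applies to the large deviation principle of \cite{Ho}, and
\[
\lambda^{-2}\log\E e^{t\lambda M}\to\Gamma(t),\qquad t\in\rr .
\]
These functions are convex, so their derivatives converge wherever $\Gamma$ is differentiable. At such points
\[
\frac1\lambda\sum_kq_k(t)\to\Gamma'(t),\qquad\text{where }q_k(t)=\frac{p_ke^{t\lambda}}{1-p_k+p_ke^{t\lambda}} .
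\]
The indices counted in (\ref{eq:profile}) are those with $q_k(t)\ge1/2$. For $\eps>0$,
\[
q_k(t-\eps)-2e^{-\eps\lambda}q_k(t)\le\ind\{q_k(t)\ge1/2\}\le(1+e^{-\eps\lambda})\,q_k(t+\eps).
\]
Sum over $k$, divide by $\lambda$ and let $\lambda\to\infty$. Then let $\eps\to0$ through values for which $\Gamma$ is differentiable at $t\pm\eps$. This gives (\ref{eq:profile}).
\end{proof}

\end{document}
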